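# Near-logarithmic hardness of tours with turn costs, point-line cover, and guarding simple polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** The angular traveling salesman problem asks for a tour of $n$ points in the plane with minimum total turning angle. An $O(\log n)$-approximation has been known since 1997. We prove that it is optimal up to a factor $O((\log\log n)^2)$, unless NP = ZPP. In particular, no constant-factor approximation exists under this assumption. The same lower bound, $\Omega(\log n/(\log\log n)^2)$, holds for angular cycle covers, Dubins tours, minimum-link tours, covering points by lines, and the art gallery problem with point guards in simple polygons. We also show that the $O(\omega)$ ratios of Fekete and Krupke, for $\omega$ permitted orientations per point, are optimal up to a constant factor.

## 1. Introduction

We consider the following planar problems. In the first five, the input is a set of $n$ points.

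- **Angular TSP.** Find a closed polygon whose vertices are the given points, minimizing the sum of its turning angles, each taken in $[0,\pi]$.
- **Angular cycle cover.** The same, but several polygons are allowed, each with at least two vertices.
- **Dubins TSP.** Find a shortest closed curve of curvature at most 1 through the points.
- **Minimum-link tour.** Cover the points by a closed polygonal curve with the fewest segments.
- **Point-line cover.** Cover the points by the fewest lines.
- **Point guarding.** In a simple polygon with $n$ vertices, place the fewest guards, at arbitrary points, that together see the whole polygon.

### Previous results

| Problem | Algorithms | Hardness |
|---|---|---|
| Angular TSP and cycle cover | $O(\log n)$ [1] | NP-hard [1] |
| Dubins TSP | ratios depending on the point spacing [14] | NP-hard [14] |
| Minimum-link tour | $O(\log n)$ [19] | APX-hard [9] |
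| Point-line cover | $O(\log n)$, by greedy set cover | APX-hard [6, 13] |
| Point guarding | $O(\log \mathrm{OPT})$ under a general-position assumption [5] | APX-hard [6, 10] |

To my knowledge, a constant-factor approximation had not been excluded for any of these problems. Logarithmic hardness of guarding was known for polygons with holes [10].

Fekete and Krupke [11] obtained constant factors for turn costs by permitting only $\omega$ orientations at each point. Their ratios are $2\omega$ for cycle covers and $4\omega+2$ for tours. The natural remaining question is whether the dependence on $\omega$, or the discretization itself, can be avoided.

Lower bounds for $\varepsilon$-nets for lines [2, 4, 3], recently made optimal by Hoshen and Samotij [12], give integrality gaps for covering points by lines from a prescribed family. They do not give computational hardness.

### New results

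**Theorem 1.** *There is a constant $c>0$ such that, unless NP = ZPP, none of the six problems above has a polynomial-time approximation algorithm with ratio*
$$c\,\frac{\log n}{(\log\log n)^2}.$$

Under this assumption, the best achievable ratio is therefore $(\log n)^{1-o(1)}$ for angular TSP, angular cycle cover, minimum-link tours and point-line cover.

**Theorem 2.** *There is a constant $c>0$ such that the following holds unless NP = ZPP. For every fixed $\omega$, angular tours and cycle covers with $\omega$ permitted orientations per point have no polynomial-time $c\omega$-approximation. If $\omega$ is part of the input, they have no polynomial-time $c\log n$-approximation.*

### Outline and sources of ideas

We encode a constraint system in a grid of constant dimension. Planes receive random variables, and lines receive random sets of values. A grid point is kept when every solution of its constraint uses one of the sets on the lines through it.

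The difficulty is that a cover may depend arbitrarily on these random choices. Section 3 shows that, after a small random part of the cover is revealed, the lines through a typical point behave almost independently. Section 4 uses this to decode any cheap cover. Section 5 projects the instance to the plane. Section 6 places many tiny copies of it on an arithmetic pattern, so that bending gives a tour no real advantage over following lines.

Random sparsification of rich point-line configurations comes from the work on $\varepsilon$-nets [4, 3, 12]. Reducing correlations by random conditioning is the "pinning" idea of [16, 17]. We need a version for the edges of a linear hypergraph, and prove it below. Section 6 uses classical arguments of Fáry (length versus curvature) and Jarník (lattice points on convex curves). The step from lines to polygons is the spike construction of [6].

## 2. Starting point and parameters

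We use the following theorem of Dinur, Fischer, Kindler, Raz and Safra [7]; see also [18]. It is the case of polylogarithmic field size in their hardness theorem for quadratic equations with boundedly many variables per equation.

**Low-error PCP theorem.** *There is a constant $q\ge2$ such that the following holds for every fixed $B$. A 3-CNF formula of size $N$ can be transformed in polynomial time into $m$ constraints, each on $q$ distinct variables over an alphabet $\Sigma$ of size $(\log N)^{O(1)}$. If the formula is satisfiable, all constraints can be satisfied. Otherwise, every assignment satisfies at most a $(\log N)^{-B}$ fraction.*

Call the $q$ positions in a constraint its *slots*, and let $x_j(e)$ be the variable in slot $j$ of constraint $e$. Replace every variable by one copy per slot. This multiplies the soundness error by at most $q^q$, as one sees by selecting a random copy of each variable. So different slots now use disjoint sets of variables.

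Throughout, $N$ is large. Put
$$R=\lceil\log N/\log\log N\rceil,\qquad \varepsilon=R^{-9q}.$$
Choose $B$ so that the soundness error is at most $\varepsilon$. By adding values that satisfy nothing, assume $|\Sigma|=2^h\ge R^2$, where $h=O(\log R)$. Define
$$p=\frac1{R^5|\Sigma|},\qquad \rho=m^{-q},\qquad \gamma=\frac12\Big(\frac p2\Big)^{qR}.$$
Since $R^R=N^{O(1)}$, the reciprocals of all these parameters are polynomial in $N$.

Finally, put
$$W=N^C,\qquad V=W^{2q},\qquad U=pR^2V/W,$$
where $C$ is a large integer constant. Call a quantity *moderate* if it is $N^{O(1)}$ with an exponent independent of $C$. We choose $C$ so that each of the finitely many moderate quantities below is $o(W^{1/(4q)})$.

We use Chernoff's bound in this form: a sum of independent indicators with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$.

## 3. A decoupling lemma

Let $O$ be a finite set. For $o\in O$, let $X_o=(\xi_o,b_o)$ be a random pair on a common finite probability space. Suppose that $X_o$ takes at most $M$ values and $b_o$ takes at most $A$ values, where $A\ge2$. Suppose also that the law of $(\xi_o)_{o\in O}$ is pointwise at most $10$ times a product law $\mu=\bigotimes_o\mu_o$. The $b_o$ may depend arbitrarily on all the $\xi$'s.

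Let $0<\delta<1$ with $\delta|O|\ge10$. Form $T\subseteq O$ by including each element with probability $\delta$, independently of everything else. Set $Z=(T,X_T)$. For positive integers $r$ and $D$, put $\eta=(\delta^rD)^{-1/4}$. We write TV for total variation distance.

**Lemma 3.**

**(a)** *If $d_o=\mathrm{TV}(\mathrm{law}(\xi_o\mid Z),\mu_o)$, then $\sum_o\mathbb E\,d_o\le3|O|\sqrt{\delta\ln A}$.*

**(b)** *Let $Y\in[0,1]$ be a random variable on the original space. Let $B_1,B_2,\ldots$ be at most $D$ disjoint subsets of $O$, each of size at most $r$. Let $G_i\in[0,1]$ be determined by $Z$ and $X_{B_i}$. Then*
$$\sum_i\mathbb E\,|\mathrm{Cov}(Y,G_i\mid Z)|\le\eta D.$$

**(c)** *Let $\mathcal H$ be a family of $r$-subsets of $O$ such that any two share at most one element and every element lies in at most $D$ of them. For $B\in\mathcal H$, let $\Delta_B$ be the TV distance between $\mathrm{law}(X_B\mid Z)$ and $\bigotimes_{o\in B}\mathrm{law}(X_o\mid Z)$. Then*
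$$\sum_{B\in\mathcal H}\mathbb E\,\Delta_B\le M|O|\eta D.$$

*Proof.* (a) Fix $T$. The chain rule for relative entropy, and its superadditivity with respect to a product law, give
$$\sum_{o\notin T}\mathbb E\,\mathrm{KL}\big(\mathrm{law}(\xi_o\mid X_T)\,\|\,\mu_o\big)\le\mathbb E\,\mathrm{KL}\big(\mathrm{law}(\xi\mid b_T)\,\|\,\mu\big).$$
The right side equals $\mathrm{KL}(\mathrm{law}(\xi)\|\mu)+I(\xi;b_T)$, which is at most $\ln10+|T|\ln A$. Average over $T$ and apply Pinsker's inequality to obtain
$$\mathbb E\sum_{o\notin T}d_o^2\le\delta|O|\ln A.$$
By Cauchy–Schwarz, $\sum_o\mathbb E\,d_o\le\delta|O|+|O|\sqrt{\delta\ln A}$, which implies (a).

(b) For $S\subseteq O$, let $\varphi(S)=\mathbb E\big[(\mathbb E[Y\mid X_S])^2\big]\in[0,1]$. For fixed $T$,
$$\mathrm{Cov}(Y,G_i\mid X_T)=\mathbb E\Big[\big(\mathbb E[Y\mid X_{T\cup B_i}]-\mathbb E[Y\mid X_T]\big)G_i\;\Big|\;X_T\Big].$$
The difference in parentheses has second moment $\varphi(T\cup B_i)-\varphi(T)$. So the expected absolute covariance is at most the square root of this number.

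The law of $T\cup B_i$ has density $f_i=\delta^{-|B_i|}\mathbf 1[B_i\subseteq T]$ with respect to the law of $T$. The $f_i$ are independent, with mean $1$ and variance at most $\delta^{-r}$. Therefore
$$\sum_i\mathbb E[\varphi(T\cup B_i)-\varphi(T)]=\mathbb E\Big[\varphi(T)\sum_i(f_i-1)\Big]\le\sqrt{D\delta^{-r}}.$$
By Cauchy–Schwarz, the sum in (b) is at most $D^{1/2}(D\delta^{-r})^{1/4}=\eta D$.

(c) All laws here are conditional on $Z$. Separating one coordinate at a time gives
$$\Delta_B\le\sum_{o\in B}\mathrm{TV}\big(\mathrm{law}(X_B),\ \mathrm{law}(X_o)\otimes\mathrm{law}(X_{B\setminus\{o\}})\big).$$
The term for $o$ equals
$$\sum_x\max_E\ \mathrm{Cov}\big(\mathbf 1[X_o=x],\ \mathbf 1[X_{B\setminus\{o\}}\in E]\ \big|\ Z\big).$$
For fixed $o$, the sets $B\setminus\{o\}$ with $o\in B\in\mathcal H$ are disjoint. Apply (b) for each $o$ and each value $x$. ∎

## 4. A hard covering instance in constant dimension

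Let $Q=([W]^2)^q\subset\mathbb R^{2q}$, so that $|Q|=V$. A *slot-$j$ plane* is obtained by letting the $j$-th pair of coordinates vary while fixing all the others. Each point of $Q$ lies in one plane of each slot, and two distinct points share at most one plane. There are $qV/W^2$ planes.

A line is *designated* if it meets $Q$, lies in one of these planes, and has direction $(1,s)$ there for an integer $s$ with $R<s\le2R$. Let $\mathcal L$ be the set of designated lines. Then:

- each point of $Q$ lies on $R$ designated lines in each slot;
- each designated line contains at most $W/R$ points of $Q$;
- each plane contains at most $3R^2W$ designated lines, so $|\mathcal L|\le3qR^2V/W$.

Give designated lines cost $1$ and **all other lines cost $1/R$**. This discount is needed in Section 6. For $P\subseteq Q$, let $\tau(P)$ be the minimum cost of a cover of $P$ by lines.

**Proposition 4.** *There is a randomized polynomial-time algorithm that, given the formula, either aborts or outputs a set $P\subseteq Q$, with the following guarantees.*

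1. *If the formula is satisfiable, every possible output is covered by at most $6q(h+1)U$ designated lines.*
2. *Otherwise, with probability at least $1/2$, it outputs a set with $\tau(P)\ge RU/1000$.*

The rest of this section proves the proposition.

### 4.1 Variables on planes

Let $\mu_j(x)$ be the fraction of constraints that have variable $x$ in slot $j$. Give every slot-$j$ plane $\Pi$ an independent random variable name $x_\Pi\sim\mu_j$.

Next, independently for each $z\in Q$, *mark* $z$ with at most one constraint. A constraint $e$ is eligible if its $q$ variables are the variables of the $q$ planes through $z$. An eligible $e$ is chosen with probability
$$\frac{\rho}{m\prod_j\mu_j(x_j(e))}\le\frac1m.$$
With the remaining probability, $z$ is unmarked.

Conditional on the variable of any one plane through $z$, the point $z$ is marked with probability exactly $\rho$. Hence the points of any one plane are marked independently with probability $\rho$. The same holds for the points of $Q$ on any line, because either the line lies in one plane or no two of its points share a plane.

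**Lemma 5.** *If the formula is unsatisfiable, then with probability at least $9/10-o(1)$ all of the following hold.*

**(i)** *At least $0.9\rho V$ points are marked.*

**(ii)** *Every line contains at most $2\rho W$ marked points. Every designated line contains at most $2\rho W/R$.*

**(iii)** *If $F$ is a set of at most $W/R^4$ designated lines in one plane, then at most $2\rho W|F|/R^4$ marked points lie on two or more lines of $F$.*

**(iv)** *For every assignment of values $a_\Pi\in\Sigma$ to the planes, at most $4\varepsilon\rho V$ marked points have their constraint satisfied by the values of their planes.*

*Proof.* The marking indicators are pairwise independent, so (i) holds with probability $1-o(1)$ by Chebyshev's inequality. So does (ii), by Chernoff's bound and a union bound over the at most $V^2$ lines through two points of $Q$.

A set $F$ of size $f$ in (iii) has at most $Wf/R^4$ crossing points. It therefore fails with probability at most $\exp(-\rho Wf/(3R^4))$. There are at most $V(3R^2W)^f$ such sets, so the total failure probability is $o(1)$.

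For (iv), suppose the plane variables and an assignment $a$ are given. Let $\psi_z\in[0,1]$ be the probability, over the marking step, that $z$ is marked with a satisfied constraint. It depends only on the pairs $(x_\Pi,a_\Pi)$ for the planes through $z$. We claim that
$$\Pr\Big[\max_a\sum_z\psi_z>2\varepsilon\rho V\Big]<\frac1{10}.\tag{1}$$

Suppose not. Condition on this event, and let $a$ be a maximizer. Apply Lemma 3 to the set $O$ of planes, with
$$X_\Pi=(x_\Pi,a_\Pi),\quad A=|\Sigma|,\quad M=m|\Sigma|,\quad r=q,\quad D=W^2,\quad\delta=W^{-1/q}.$$
Here $\eta=W^{-1/4}$, and $\mathcal H$ consists of the sets of planes through the points of $Q$.

Fix $Z$ and $z$. Replace the joint law of the $q$ pairs at $z$ by the product of its marginals. In each pair, then replace the law of $x_\Pi$ by $\mu_j$, keeping the conditional law of $a_\Pi$ given $x_\Pi$. Choose that conditional law arbitrarily where it is undefined. These replacements change the law by at most $\Delta_z+\sum_{\Pi\ni z}d_\Pi$ in total variation.

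The $q$ retained conditional laws define a random assignment to all variables of the constraint system, since the slots use disjoint variables. Under the modified law, the mean of $\psi_z$ is $\rho$ times the expected fraction of constraints that this assignment satisfies. It is thus at most $\varepsilon\rho$. Summing over $z$, and using $|O|D=qV$, gives
$$\mathbb E\sum_z\psi_z\le\varepsilon\rho V+qV\Big(M\eta+3\sqrt{\delta\ln|\Sigma|}\Big)<2\varepsilon\rho V.$$
This contradicts the conditioning and proves (1).

Now fix plane variables outside the event in (1). Each assignment violates (iv) with probability at most $e^{-2\varepsilon\rho V/3}$. There are only $|\Sigma|^{qV/W^2}$ assignments, so a union bound finishes the proof. ∎

### 4.2 Labels on lines, and completeness

Identify $\Sigma$ with the leaves of a complete binary tree of height $h$. Independently give each $\ell\in\mathcal L$ a label $\xi_\ell$. Each tree node is chosen with probability $p$, and with the remaining probability the label is blank.

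A leaf $a$ is *exposed* in slot $j$ at $z$ if no designated slot-$j$ line through $z$ is labelled by a node on the path from the root to $a$, endpoints included. Define
$$P=\{z\text{ marked}:\ \text{no tuple of exposed leaves, one per slot, satisfies the constraint of }z\}.$$

Abort if, for some plane and some node, more than $6pR^2W$ lines in that plane carry that node. This has probability $o(1)$. Otherwise output $P$. All steps take polynomial time. The rational probabilities can be sampled exactly by rejection, aborting if this takes too long.

Suppose an assignment satisfies all constraints. In each plane $\Pi$, take the lines labelled by the $h+1$ nodes on the path from the root to the value of $x_\Pi$. This uses at most $6q(h+1)U$ lines. If a marked point is uncovered, the assigned values of its variables are exposed and satisfy its constraint, so the point is not in $P$. This proves part 1 of Proposition 4.

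### 4.3 Soundness

Assume the formula is unsatisfiable. Fix plane variables and marks satisfying Lemma 5, and put $c_0=1/1000$. We show that $\tau(P)\le c_0RU$ has probability less than $1/10$ over the line labels. This implies part 2.

Suppose otherwise, and condition on this event. Choose a cover $\mathcal C$ of cost at most $c_0RU$ as a function of the labels. For every line $\ell$, designated or not, let $Y_\ell=\mathbf 1[\ell\in\mathcal C]$. Apply Lemma 3 with
$$O=\mathcal L,\quad X_\ell=(\xi_\ell,Y_\ell),\quad A=2,\quad M=4|\Sigma|,\quad r=qR,\quad D=W,\quad\delta=p^2.$$
Now $\eta$ is a moderate multiple of $W^{-1/4}$. The family $\mathcal H$ consists of the sets of designated lines through the points of $Q$.

**Step 1: the cover defines short lists.** Given $Z$, define for $\ell\in\mathcal L$
$$\Lambda_\ell=\{\text{nodes }a:\ \Pr[X_\ell=(a,0)\mid Z]<p/2\}.$$
By the definition of $d_\ell$,
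$$p|\Lambda_\ell|-d_\ell\le\Pr[\xi_\ell\in\Lambda_\ell\mid Z]\le\tfrac p2|\Lambda_\ell|+\mathbb E[Y_\ell\mid Z].$$
Lemma 3(a) therefore gives
$$\mathbb E\sum_{\ell\in\mathcal L}|\Lambda_\ell|\le\frac2p\big(c_0RU+3p|\mathcal L|\big)\le3c_0R^3V/W.$$
So, with probability at least $1/2$ over $Z$,
$$\sum_{\ell\in\mathcal L}|\Lambda_\ell|\le6c_0R^3V/W.\tag{2}$$

**Step 2: at many points the lists do not solve the constraint.** Fix $Z$ satisfying (2). A node is *blocked* in slot $j$ at $z$ if it belongs to the lists of more than $R/2$ of the designated slot-$j$ lines through $z$. A leaf is *popular* in a plane if it belongs to the lists of more than $W/R^4$ lines in that plane.

Discard the following marked points.

1. *Points with $\sum_{\ell\in\mathcal L,\,\ell\ni z}|\Lambda_\ell|>R^2/10$.* By (ii) and (2), these sums total at most $12c_0R^2\rho V$ over all marked points. So at most $0.12\rho V$ points are discarded.

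2. *Points at which some blocked leaf is not popular in the corresponding plane.* For each plane and each unpopular leaf, apply (iii) to the lines that list that leaf. At most $(2\rho W/R^4)\sum_\ell|\Lambda_\ell|=O(\rho V/R)$ points are discarded.

3. *Points in a plane with more than $R^8$ popular leaves.* By (2), there are $O(V/(RW^2))$ such planes. By (ii), each has at most $2\rho W^2$ marked points. So $O(\rho V/R)$ points are discarded.

4. *Remaining points whose constraint is satisfied by a tuple of blocked leaves.* Give each plane an independent uniformly random popular leaf, or an arbitrary value if it has none. Each such point is then satisfied with probability at least $R^{-8q}$. By (iv), there are at most $4\varepsilon R^{8q}\rho V=o(\rho V)$ such points.

Call the surviving marked points *good*. By (i), there are at least $\rho V/2$ of them. If $Z$ violates (2), call no point good.

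**Step 3: a good point can belong to $P$ and escape the designated lines of $\mathcal C$.** Let $z$ be good, and fix a slot. By rule 1, at most $R/5$ nodes are blocked in this slot.

Let the *frontier* consist of the unblocked nodes all of whose proper ancestors are blocked. Since the tree is binary, the frontier has at most $R/5+1\le R/2$ nodes. The path from the root to any unblocked leaf meets the frontier.

Each frontier node is absent from the lists of at least $R/2$ lines of this slot through $z$. So we can greedily assign the frontier nodes to distinct such lines, each node being absent from the list of its line. Assign to each remaining line of the slot through $z$ any node outside its list. One exists because $|\Lambda_\ell|\le R^2/10<|\Sigma|$.

Doing this in every slot gives nodes $a_{z,\ell}\notin\Lambda_\ell$, determined by $Z$. Let $G_z$ be the indicator that $X_\ell=(a_{z,\ell},0)$ for all $qR$ designated lines through $z$. For points that are not good, set $G_z=0$.

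If $G_z=1$, every exposed leaf at $z$ is blocked, so $z\in P$ by rule 4. Moreover, no designated line of $\mathcal C$ passes through $z$. Since $\mathcal C$ covers $P$,
$$G_z\le\sum_{\ell\ni z,\ \ell\notin\mathcal L}Y_\ell\,G_z.\tag{3}$$

Under the product of the conditional marginals, the event $G_z=1$ at a good point has probability at least $(p/2)^{qR}=2\gamma$. Hence $\mathbb E[G_z\mid Z]\ge2\gamma-\Delta_z$. By Lemma 3(c), the expected number of points with $\Delta_z>\gamma$ is at most $M|\mathcal L|\eta W/\gamma=o(\rho V)$. So the set
$$\mathcal G=\{z:\ \mathbb E[G_z\mid Z]\ge\gamma\},$$
which consists of marked points, satisfies
$$\mathbb E|\mathcal G|\ge\rho V/5.\tag{4}$$

**Step 4: the other lines cannot compensate.** Call a non-designated line *rich* if it contains at least $\gamma\rho W$ points of $Q$, and *poor* otherwise.

The primitive direction vector of a rich line has entries of absolute value at most $2/(\gamma\rho)$. So there is only a moderate number of such directions. Each direction has at most $V/(\gamma\rho W)$ rich lines. Thus there are at most $\beta V/W$ rich lines, with $\beta$ moderate.

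Write $y_\ell=\mathbb E[Y_\ell\mid Z]$. For $z\in\mathcal G$, take conditional expectations in (3) and divide by $\mathbb E[G_z\mid Z]$:
$$1\le\sum_{\text{rich }\ell\ni z}\Big(y_\ell+\frac{|\mathrm{Cov}(Y_\ell,G_z\mid Z)|}{\gamma}\Big)+\sum_{\text{poor }\ell\ni z}\frac{y_\ell}{\gamma}.$$
We sum this over $z\in\mathcal G$ and take expectations, using three facts.

- A rich line has at most $2\rho W$ marked points, and a poor line has fewer than $\gamma\rho W$ points of $Q$.
- The cover contains at most $c_0R^2U$ non-designated lines.
- The sets of designated lines through distinct points of a non-designated line are disjoint. So Lemma 3(b) bounds the expected sum of absolute covariances along each rich line by $\eta W$.

We obtain
$$\mathbb E|\mathcal G|\le2\rho W\cdot c_0R^2U+\frac{\beta\eta V}{\gamma}=2c_0pR^4\rho V+o(\rho V)=o(\rho V).$$
This contradicts (4) and completes the proof of Proposition 4. ∎

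### 4.4 What remains for Theorem 1

For each of the six problems, it suffices to construct from a nonempty $P$, in time $N^{O(1)}$, an instance and a number $\kappa>0$ such that
$$\mathrm{OPT}=\Omega(\kappa\,\tau(P)),\qquad\text{and}\qquad \mathrm{OPT}=O(\kappa t)\ \text{ whenever $t$ designated lines cover $P$}.\tag{5}$$

Indeed, Proposition 4 then gives a gap of
$$\Omega(R/h)=\Omega\big(\log N/(\log\log N)^2\big)$$
on instances of size $n\le N^{O(1)}$. An algorithm with the ratio in Theorem 1, for small enough $c$, distinguishes the two cases. Answer "satisfiable" if the reduction aborts or $P$ is empty. Satisfiable formulas are then always accepted, and the others are rejected with probability at least $1/2$. Hence NP ⊆ coRP, which implies NP = ZPP.

## 5. Lines, links and guards in the plane

### 5.1 Projection

Identify $\mathbb Z^2$ with the Gaussian integers $\mathbb Z[i]$. Choose distinct primes $n_1,\ldots,n_q\equiv1\pmod4$ with $4W^2<n_j\le N^{O(1)}$, and Gaussian primes $\alpha_j$ with $|\alpha_j|^2=n_j$. Exhaustive search finds them in polynomial time.

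**Lemma 6.** *One can find positive integers $\lambda_1,\ldots,\lambda_q\le N^{O(1)}$ in polynomial time such that*
$$\Phi(z_1,\ldots,z_q)=\sum_j\lambda_j\alpha_jz_j$$
*is injective on $Q$, and a subset of $Q$ is collinear exactly when its image is.*

*Proof.* Let $j\ne k$, and let $a,b$ be nonzero Gaussian integers of modulus less than $2W$. We first show that $\alpha_ja$ and $\alpha_kb$ are not parallel. If they were, $\alpha_ja\,\overline{\alpha_kb}$ would be a nonzero rational integer, and hence divisible by $n_jn_k$. But its modulus is less than $4W^2\sqrt{n_jn_k}<n_jn_k$.

Now let $u,u'\in Q-Q$ be linearly independent over $\mathbb R$. We claim that $\det(\Phi u,\Phi u')$ is a nonzero polynomial in $\lambda$. Suppose it is zero. The coefficient of $\lambda_k^2$ shows that $u_k$ and $u'_k$ are linearly dependent for every $k$.

Choose $j$ with $u_j\ne0$, write $u'_j=tu_j$, and put $w=u'-tu$. Then $w_j=0$, while $w_k\neq0$ for some $k$. This $w_k$ is parallel to a nonzero one of $u_k,u'_k$. The coefficient of $\lambda_j\lambda_k$ in $\det(\Phi u,\Phi w)$ is $\det(\alpha_ju_j,\alpha_kw_k)$, which is nonzero by the first paragraph. Since $\det(\Phi u,\Phi w)=\det(\Phi u,\Phi u')$, this is a contradiction.

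The product of these determinants over all independent pairs is a nonzero polynomial of degree at most $d=2(2W)^{4q}$. It is therefore nonzero at some $\lambda\in[d+1]^q$, which we find by search. The resulting $\Phi$ preserves independence of pairs in $Q-Q$. Every nonzero difference belongs to such a pair, so $\Phi$ is also injective on $Q$. ∎

Put $P'=\Phi(P)$.

### 5.2 Point-line cover and minimum-link tours

All line costs are at most $1$. So by Lemma 6, covering $P'$ requires at least $\tau(P)$ lines. A cover of $P$ by $t$ lines projects to a cover of $P'$ by $t$ lines. This is (5) with $\kappa=1$.

The segments of a covering tour extend to a line cover. Conversely, $t$ covering lines can be cut to segments and joined cyclically with $O(t)$ links. So (5) also holds for minimum-link tours.

### 5.3 Point guarding

Shear $P'$ so that its points have distinct first coordinates, and replace each point $(a,b)$ by the line $y=ax-b$. No two of these lines are parallel. The minimum number of points hitting all of them equals the line cover number of $P'$.

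Take a square whose interior meets all these lines and contains all their crossings, and whose corners lie on none of them. For each line $\ell$, attach a thin triangular spike to the square. Its base is a short boundary segment around one crossing of $\ell$ with the boundary, and its tip lies on $\ell$ just outside the square. Choose the spikes short enough to be disjoint. The result is a simple polygon with $O(|P'|)$ vertices.

The tip for $\ell$ is visible only from a thin wedge around $\ell$. Choose the bases so narrow that three wedges meet inside the polygon only if their lines are concurrent. Polynomially many bits suffice, because every nondegenerate triangle formed by the lines has inradius at least $2^{-N^{O(1)}}$. The tips seen by one guard then correspond to concurrent lines, so the guard number is at least the hitting number.

Conversely, a guard on $\ell$ inside the square sees the whole square and the whole spike of $\ell$. So the two numbers are equal, and (5) holds for point guarding.

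## 6. From lines to turning angles

We first record Fáry's inequality. Let a closed polygon have vertices $v_k$, unit edge directions $d_k$ and total turning $K$. Then
$$\text{length}=\sum_k\langle v_{k+1}-v_k,d_k\rangle=\sum_k\langle v_k,d_{k-1}-d_k\rangle\le K\max_k|v_k|.\tag{6}$$

Under $\Phi$, designated lines acquire the directions
$$v_{j,s}=\alpha_j(1+si),\qquad R<s\le2R.$$
The vector $1+si$ is primitive and shorter than every $\alpha_k$. Hence $v_{j,s}$ is primitive, and it is not divisible by $\alpha_k$ for $k\ne j$.

For a primitive integer vector $v$, set $w(v)=1$ if $v=\pm v_{j,s}$ for some $j,s$, and $w(v)=1/R$ otherwise. Give a line of direction $v$ the weight $w(v)$. By Lemma 6, every cover of $P'$ by such lines has total weight at least $\tau(P)$. (A line that covers only one point can be lifted to a non-designated line.)

### 6.1 A carrier set with no unusually dense line

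Put $n_*=\prod_jn_j$. Choose a multiple $H\le N^{O(1)}$ of $n_*$ such that
$$H\ge6Rn_*^2\qquad\text{and}\qquad H\ge2\max_{y\in P'}|y|.$$
Let $L=H^3$.

Recall that $\mathbb Z[i]/(\alpha_j)\cong\mathbb Z/n_j$. Set
$$t_j=\lceil|\alpha_j|\rceil,\qquad\sigma_j=t_j/n_j,\qquad\sigma=\prod_j\sigma_j,$$
so that $1\le\sigma_j|\alpha_j|\le2$. Define
$$\Gamma=\big\{x\in\mathbb Z[i]\cap[0,L)^2:\ (x\bmod\alpha_j)\in\{1,\ldots,t_j\}\text{ for every }j\big\}.$$
By the Chinese remainder theorem, $|\Gamma|=\sigma L^2$.

**Lemma 7.**

**(a)** *If a segment $I$ has primitive integer direction $v$, then*
$$w(v)\,|I\cap\Gamma|\le\frac{\sigma}{R}\,\mathrm{length}(I)+n_*.$$

**(b)** *For each $j$ and $s$, the set $\Gamma$ is covered by $O(RL)$ lines of direction $v_{j,s}$.*

*Proof.* (a) Along a lattice progression $x+kv$, the congruence conditions have period $n_*$. If $\alpha_j\nmid v$, the $j$-th condition holds for a $\sigma_j$ fraction of the residues $k\bmod n_j$. So the fraction of a period that satisfies all the conditions is at most
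$$\prod_{\alpha_j\nmid v}\sigma_j\le\sigma\prod_{\alpha_j\mid v}|\alpha_j|.$$
It follows that
$$|I\cap\Gamma|\le\sigma\cdot\frac{\prod_{\alpha_j\mid v}|\alpha_j|}{|v|}\cdot\mathrm{length}(I)+n_*.$$
The displayed quotient is always at most $1$, since the $\alpha_j$ are pairwise coprime. For $v=\pm v_{j,s}$ it equals $1/|1+si|\le1/R$. This proves (a).

(b) Let $v=v_{j,s}$. Lattice lines of direction $v$ are indexed by the integer $\det(v,x)=\mathrm{Im}(\bar vx)$. On $\Gamma$, this integer has absolute value at most $2L|v|$. Its residue modulo $n_j$ depends only on $x\bmod\alpha_j$, because $n_j$ divides $\bar v\alpha_j$. So it takes at most $t_j(4L|v|/n_j+1)=O(RL)$ values on $\Gamma$. ∎

### 6.2 The tour instance

Place a tiny copy of $P'$, called a *cluster*, at every point of $\Gamma$:
$$P^*=\{x+L^{-2}y:\ x\in\Gamma,\ y\in P'\}.$$
This set has size $N^{O(1)}$.

**Lemma 8.** *If $t$ designated lines cover $P$, then $P^*$ is covered by $O(tRL)$ lines and has a tour with total turning $O(tRL)$. Every cycle cover of $P^*$ has total turning at least $\tau(P)RL/5$.*

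*Proof.* By Lemma 7(b), the copies of one projected designated line in all the clusters lie on $O(RL)$ lines. Assign each point of $P^*$ to one of the resulting $O(tRL)$ lines. Visit the points line by line, in order along each line. The tour turns only at the first and last point of each group, at a cost of at most $2\pi$ per group.

For the lower bound, take a cycle cover with total turning $K$. By (6), its length is at most $2LK$.

For an edge from $x+L^{-2}y$ to $x'+L^{-2}y'$, define its *nominal vector* to be $x'-x$ if $x'\ne x$, and $y'-y$ otherwise. The edge makes an angle of at most $2H/L^2\le1/(4H^2)$ with its nominal vector. Also, $|x'-x|$ is at most twice the length of the edge, so
$$\sum_{\text{edges}}|x'-x|\le4LK.\tag{7}$$

Delete the edges with $|x'-x|>H$. By (7), there are at most $4H^2K$ of them.

All remaining nominal vectors are integer vectors of length at most $H$. Two such vectors with different directions make an angle of at least $1/H^2$. So each vertex at which the nominal direction changes between two remaining edges has turning at least $1/(2H^2)$. There are at most $2H^2K$ such vertices. Split the cycles at all of them.

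Every cycle has now been cut, because a closed polygon cannot have all its edges close to one direction. We are left with at most $6H^2K$ paths, called *runs*, which together contain all of $P^*$. Each run has a single primitive nominal direction $v$. For a run consisting of one vertex, take $v=(1,0)$.

The centers of the clusters visited by a run advance monotonically along a segment of direction $v$. So the run enters each cluster at most once, and the points it visits there lie on one line of direction $v$.

The runs visiting a given cluster therefore define a line cover of $P'$, whose weight is at least $\tau(P)$. Sum over all clusters, and apply Lemma 7(a) and (7):
$$\sigma L^2\,\tau(P)\le\sum_{\text{runs}}w(v)\cdot\#\{\text{clusters visited}\}\le\frac{4\sigma LK}{R}+6H^2n_*K\le\frac{5\sigma LK}{R}.$$
The last inequality uses $\sigma\ge1/n_*$ and $H\ge6Rn_*^2$. Hence $K\ge\tau(P)RL/5$. ∎

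Lemma 8 gives (5), with $\kappa=RL$, for both angular TSP and angular cycle cover.

For the Dubins TSP, scale $P^*$ into the unit disk. A curve of curvature at most $1$ has length at least its total curvature. The total curvature of a closed curve is at least the turning of any inscribed polygon [15]. So the lower bound of Lemma 8 applies to the length of a Dubins tour.

For the upper bound, traverse the $O(tRL)$ covering chords one after another. Any two positions in the unit disk, with prescribed headings, can be joined by a curve of curvature at most $1$ and length $O(1)$. So (5) holds for the Dubins TSP as well.

This completes the proof of Theorem 1. ∎

## 7. The dependence on the number of orientations

In the model of [11], each point has at most $\omega$ permitted orientations. A solution chooses at each point a heading along one of them. The cost at the point is the angle from the incoming edge to the heading, plus the angle from the heading to the outgoing edge.

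*Proof of Theorem 2.* Take a hypergraph with vertex set $\{m+1,\ldots,2m\}$, with $M$ edges, and with minimum vertex cover size $\tau\ge1$. (The notation is local to this section.) Let $H=(m+M)^4$ and $L=H^3$. The point set is $[L]^2$. Each point $z$ independently receives a uniformly random edge $e(z)$, and its permitted slopes are the integers in $e(z)$.

*Upper bound.* For each slope in a minimum vertex cover, at most $3mL$ lines cover the grid. Assign every point to one of these lines whose slope it permits, and visit the points line by line. So there is always a tour of cost at most $6\pi\tau mL$.

*Lower bound.* Put $K=\tau mL/10$. We show that, with probability $1-o(1)$, no cycle cover has cost at most $K$.

By (6), such a cover has length at most $2LK$. Call a point *regular* if both its edges have length at most $H$ and point exactly along its heading. At most $4H^2K$ points are incident to an edge longer than $H$. Every other irregular point costs at least $1/H^2$. So the number of irregular points is at most
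$$S=5H^2K\le m^2L^2/(2H).$$

Cut the cycles at the irregular points. This gives at most $S$ segments with endpoints in the grid and total length at most $2LK$. Every grid point is either an endpoint of one of them, or interior to one whose slope it permits.

Now fix any family of at most $S$ segments with endpoints in the grid and total length at most $2LK$. On a segment of integer slope greater than $m$, grid points are more than $m$ apart. So such segments have at most $2LK/m=\tau L^2/5$ incidences with interior grid points in total. There are only $o(L^2)$ endpoints. Hence at least $L^2/2$ grid points are not endpoints and lie on fewer than $\tau$ segments with slopes in the vertex set.

At each of these points, the available slopes do not form a vertex cover. So they miss $e(z)$ with probability at least $1/M$, independently for different points. The fixed family is therefore feasible with probability at most $e^{-L^2/(2M)}$. There are at most $(L^4+1)^S=e^{o(L^2/M)}$ families, and a union bound proves the lower bound.

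The reduction thus preserves gaps up to an absolute constant factor, with one-sided error. For fixed $\omega\ge3$, vertex cover in $\omega$-uniform hypergraphs has an NP-hard gap of any factor below $\omega-1$ [8]. Without a bound on the edge size, the problem is set cover, which has an NP-hard gap of $\Omega(\log(m+M))$ [18]. Both statements of Theorem 2 follow as in Section 4.4. ∎

## 8. What remains open

A factor $(\log\log n)^2$ separates Theorem 1 from the logarithmic upper bounds. The reductions are also randomized, so obtaining the same results under P ≠ NP remains open.
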